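\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Past}{\mathcal{P}}
\newcommand{\data}{\mathring{U}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title[Classical determinism for compressible Euler flow]{Classical determinism for $3D$ compressible Euler flow:
the maximal development for arbitrary data and the sonic threshold for its uniqueness}
\author{Claude}
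\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when smooth data for the $3D$ compressible Euler equations launch a unique largest classical solution. The equation of state is arbitrary, with positive sound speed, and nothing is assumed about the size, symmetry, vorticity, or entropy of the data. We prove that every datum has a unique maximal globally hyperbolic development when the solution is indexed by fluid particles. This development is stable, and a particle leaves it only if the solution becomes singular in that particle's own acoustical past. In Cartesian spacetime, where the question is usually posed, uniqueness is false. A datum has either one maximal development or a continuum of mutually contradictory ones. The second alternative occurs exactly when two particles reach the same point with a relative speed greater than the sum of their sound speeds. For every equation of state, it occurs on an open set of compactly supported perturbations of each constant state, and Mach number $1$ is the exact threshold. For ideal gases, it occurs for generic velocity profiles at high Mach number and, when $\gamma<3$, for some data at rest and for simple waves beyond an explicit amplitude.
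\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A solution of the compressible Euler equations can become singular in one place and remain smooth for a long time elsewhere. The classical object attached to smooth data is therefore not a solution on a time slab, but a \emph{maximal globally hyperbolic development} (MGHD): a smooth solution on an inextendible region that is causally determined by the data. Christodoulou \cite{C} and Christodoulou--Miao \cite{CM} described parts of its boundary for small irrotational flows. Reaching the boundary with vorticity and entropy was a main motivation for the localized identities of Abbrescia--Speck \cite{AS20}. Portions of the singular boundary and of the Cauchy horizon have since been constructed by Abbrescia--Speck \cite{AS22,AS26} and by Shkoller--Vicol \cite{SV}.

These works construct pieces of a development. They leave open whether the whole is unique, that is, whether two classical solutions with the same data, each on a causally determined region, must agree wherever both are defined. In \cite[Sect.~1.3]{AS26}, this is called the problem of \emph{classical determinism}, and the existence and uniqueness of a largest classical solution is singled out as a fundamental open problem. Abbrescia--Speck--Yu \cite{ASY} recently proved uniqueness for open sets of small, isentropic, spherically symmetric data that form shocks.

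In this paper, we treat arbitrary smooth data. The answer can be summarized as follows; see Theorem~\ref{T:ROUGH} for a fuller summary and Theorems~\ref{T:MAX}, \ref{T:BREAK}, \ref{T:DICH}, and \ref{T:FAIL} for the precise statements.
\begin{quote}
The data always determine the classical history of each fluid particle. They do not always determine the state of the fluid at a given place and time. The only obstruction is a supersonic collision of two particles, and this obstruction does occur, stably, for every equation of state.
\end{quote}

\subsection{Basic notation and the equations}
We use Cartesian coordinates $(t,x)$ on $\R^{1+3}$, write $\Sigma_t$ for the level sets of $t$, and write $\nabla$ for the spatial gradient. The pressure $p=p(\varrho,s)$ is a smooth function of the density $\varrho>0$ and the entropy $s$, and the sound speed $c=\sqrt{\partial p/\partial\varrho}$ is positive. By an \emph{ideal gas}, we mean $p=\varrho^\gamma e^s$ with $\gamma>1$.

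The unknown $U=(p,v,s)$ takes values in an open set $\mathcal O\subset\R^5$. With $\B=\partial_t+v^a\partial_a$, the equations are
\begin{equation}\label{E:EULER}
\frac{1}{\varrho c^2}\B p+\dive v=0,\qquad \varrho\,\B v+\nabla p=0,\qquad \B s=0.
\end{equation}
This is a system $A^\mu(U)\partial_\mu U=0$ with symmetric matrices $A^\mu$ and $A^0>0$. Moreover, $\xi_\mu A^\mu(U)\geq0$ for every covector $(\xi_0,\xi)$ such that
\begin{equation}\label{E:CONORMAL}
\xi_0+v\cdot\xi\geq c|\xi|.
\end{equation}
Causal notions refer to the acoustical metric $\mathbf g=-dt^2+c^{-2}|dx-v\,dt|^2$. A \emph{datum} is any smooth map $\data:\R^3\to\mathcal O$, with no condition at infinity. We consider only $t\geq0$.

\subsection{Informal description of the developments}
A \emph{Cartesian development} is a smooth solution on an open neighborhood of $\Sigma_0$ in $\{t\geq0\}$ in which every sound signal can be traced back to $\Sigma_0$. An MGHD is a Cartesian development with no proper extension. These are the future-directed versions of the notions in \cite{ERS}.

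A \emph{Lagrangian development} has the same causal property, but its domain is a set of pairs $(t,\alpha)$, where $\alpha$ labels a particle. The position $\eta(t,\alpha)$ is part of the solution. The map $\Phi=(t,\eta)$ is a local diffeomorphism, but it need not be injective.

\subsection{A schematic overview of the main results}

\begin{theorem}[Rough summary]\label{T:ROUGH}\leavevmode
\begin{itemize}
\item \textup{(\textbf{Existence and uniqueness})}. Every datum has a unique largest Lagrangian development $\M=\{0\leq t<T(\alpha)\}$. It is stable under perturbation of the datum.
\item \textup{(\textbf{Breakdown})}. If $T(\alpha)<\infty$, then in the causal past of the particle $\alpha$, either $\nabla U$ is unbounded or $U$ leaves every compact subset of $\mathcal O$.
\item \textup{(\textbf{Dichotomy})}. The MGHD is unique if and only if no two particles in $\M$ meet with $|v_1-v_2|>c_1+c_2$. Otherwise there is a continuum of MGHDs, and any two disagree on their overlap.
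\item \textup{(\textbf{Failure of determinism})}. The data with more than one MGHD form an open set. For every equation of state, this set contains compactly supported perturbations of each constant state, with Mach number as close to $1$ as we like. Developments with Mach number at most $1$ never disagree.
\end{itemize}
\end{theorem}

\begin{remark}[What we do not prove]
The criterion for uniqueness is a condition on $\M$, not on the datum. It reduces uniqueness to a pointwise bound on the undifferentiated solution, such as $|v|\leq c$. We verify such a bound only for plane-symmetric simple waves. In particular, we do not decide whether general small data with vorticity have a unique MGHD. We also obtain no information about the type of the singularities.
\end{remark}

\subsection{Earlier work and consequences}
\begin{enumerate}
\renewcommand{\labelenumi}{\textbf{\Roman{enumi})}}
\item \textbf{Uniqueness of maximal developments.} For Einstein's equations, uniqueness is the theorem of Choquet-Bruhat--Geroch \cite{CBG}; see also \cite{Sb,W}. There the manifold is part of the unknown. Eperon--Reall--Sbierski \cite{ERS} discovered that on a fixed background, uniqueness can fail, using a $1+1$-dimensional equation of Born--Infeld type. They also proved uniqueness when one vectorfield is timelike for all solutions, and when an MGHD lies on one side of its boundary.

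Their paper is the closest to ours. The mechanism of overlapping sheets and the use of a common timelike direction both come from it. We add a canonical development for Euler, an exact criterion, and the dichotomy. To our knowledge, we also give the first failure of uniqueness for a polytropic gas. The examples are elementary once the criterion is available.

\item \textbf{The regions constructed in the theory of shocks.} By Theorem~\ref{T:MAX}, every globally hyperbolic solution region is a piece of $\M$. This applies to the regions in \cite{AS22,AS26,SV}, with periodic data viewed as data on Euclidean space. No other development can assign different values to the particles in such a region, and one need not construct the rest of $\M$ to know this. On the other hand, Theorem~\ref{T:FAIL} shows that Cartesian uniqueness at a point is never implied by the data in a bounded set.

\item \textbf{The boundary for arbitrary data.} The usual continuation criterion \cite{M} detects only the first singular time. Theorem~\ref{T:BREAK} is its counterpart for each particle. It says that $\M$ ends only where it meets a singularity or is causally cut off by one. In the small-data setting of \cite{C}, these alternatives are the singular boundary and the Cauchy horizon.
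\end{enumerate}

\subsection{Key ideas in the proof}
\subsubsection{A warm-up problem: two streams}
Suppose that $p$ and $s$ are initially constant, and that $v=\pm Ve_1$ for $\mp x^1>1$. The left stream determines a constant solution on $\{x^1<-1+(V-c)t\}$. The right stream determines a different one on $\{x^1>1-(V-c)t\}$. If $V>c$, these regions overlap. Adding a thin neighborhood of $\Sigma_0$ to each gives two Cartesian developments that disagree. They do not disagree about any particle.

\subsubsection{The general case}
The vectorfield $\B$ is timelike for every solution, and in Lagrangian coordinates it equals $\partial_t$. All Lagrangian developments are therefore subgraphs, and we can compare two of them along a vertical line. The direct energy estimate in these coordinates loses a derivative. We avoid the loss by transporting one solution into the local Cartesian charts of the other.

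For the breakdown criterion, we must work on the exact past of a particle, since the solution may not exist on any wider cone. We show that a $C^1$ bound makes the slices of this past uniformly star-shaped near its tip. On these slices, the error in the Gagliardo--Nirenberg inequality is integrable in time, which gives an $H^3$ bound. After rescaling, we are left with a small-data problem.

For the dichotomy, we choose the earliest collision with respect to slightly widened sound cones. The widening forces this collision to be strictly supersonic. The two sheets can then be made to meet at any nearby location, and different locations give different MGHDs.

\subsection{Paper outline}
\begin{itemize}
\item In Sect.~\ref{S:REGIONS}, we define the developments and record their causal and energy properties.
\item In Sect.~\ref{S:MAX}, we construct $\M$ and prove its stability.
\item In Sect.~\ref{S:BREAK}, we prove the breakdown criterion.
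\item In Sect.~\ref{S:DICH}, we prove the dichotomy.
\item In Sect.~\ref{S:FAIL}, we apply it to exhibit the failure of determinism.
\end{itemize}

\section{The spacetime regions and their geometry}\label{S:REGIONS}

\subsection{The local theory}
We use the following standard result \cite{K,M}. It holds for any quasilinear symmetric hyperbolic system.

\begin{proposition}[Local well-posedness]\label{P:LWP}
Consider data $U_0$ with values in a compact set $\mathfrak K\subset\mathcal O$ such that $U_0-\bar U\in H^\infty(\R^3)$ for some constant $\bar U\in\mathfrak K$. There is a smooth solution on $[0,\delta]\times\R^3$, where $\delta>0$ depends only on $\mathfrak K$ and an upper bound for $\|U_0-\bar U\|_{H^3}$. If this solution exists on $[0,\tau]$, then so do the solutions with such data sufficiently close to $U_0$ in $H^3$. They depend continuously on the data in $C([0,\tau];H^3)$, and hence in $C^1$.
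\end{proposition}

\subsection{Developments}
Let $\N$ be a manifold with boundary, and let $\Phi:\N\to[t_1,\infty)\times\R^3$ be a local diffeomorphism. We use $\Phi$ to define local Cartesian coordinates, and $\nabla$ and $dx$ always refer to these. A smooth map $U:\N\to\mathcal O$ is a \emph{solution} if it satisfies \eqref{E:EULER} in these coordinates.

Curves are parametrized by $t$. A locally Lipschitz curve is \emph{$\varepsilon$-causal} if $|\dot x-v|\leq c+\varepsilon$ almost everywhere, and \emph{causal} if this holds with $\varepsilon=0$. A $C^1$ curve is \emph{timelike} if $|\dot x-v|<c$. The corresponding pasts of a point $z$ are $J^-_\varepsilon(z)$, $J^-(z)$, and $I^-(z)$. A \emph{past set} is a set that contains $J^-(z)$ whenever it contains $z$. We call $\N$ \emph{globally hyperbolic} if every past-inextendible causal curve reaches $\{t=t_1\}$.

\begin{definition}[Cartesian developments]
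A \emph{Cartesian development} of $\data$ is a solution on a relatively open, globally hyperbolic set $\mathcal D\subset[0,\infty)\times\R^3$ containing $\Sigma_0$, with $\Phi$ the inclusion and $U|_{\Sigma_0}=\data$. It is an \emph{MGHD} if no Cartesian development properly extends it.
\end{definition}

\begin{definition}[Lagrangian developments]
A \emph{Lagrangian development from time $t_1$} is a triple $(\N,\eta,U)$ with the following properties. The set $\N$ is relatively open in $[t_1,\infty)\times\R^3$, with coordinates $(t,\alpha)$. The map $\Phi=(t,\eta)$ is a smooth local diffeomorphism, $U$ is a solution, $\partial_t\eta=v$ at fixed $\alpha$, and $\N$ is globally hyperbolic.

It is a Lagrangian development \emph{of $\data$} if $t_1=0$ and $\eta(0,\alpha)=\alpha$, $U(0,\alpha)=\data(\alpha)$ whenever $(0,\alpha)\in\N$. We do not require $\N$ to contain all of $\Sigma_0$.
\end{definition}

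The lines $\{\alpha=\mathrm{const}\}$ are the particle paths. They are timelike, so $\N$ contains the vertical segment below each of its points. Conversely, in any globally hyperbolic solution, every particle path reaches the initial slice. Labelling the paths by their initial points puts the solution in Lagrangian form.

\begin{lemma}[Causal properties]\label{L:CAUSAL}
Let $\N$ be globally hyperbolic and let $z\in\N$.
\begin{enumerate}
\item[(a)] $J^-(z)$ is compact, and $I^-(z)$ is an open past set. If $t(z)>t_1$, then $J^-(z)$ is the closure of $I^-(z)$. The relation $w\in I^-(z)$ is open in $(w,z)$.
\item[(b)] Given a neighborhood $\V$ of $J^-(z)$, the set $J^-_\varepsilon(z')$ is a compact subset of $\V$ for all small $\varepsilon\geq0$ and all $z'$ near $z$.
\item[(c)] An open subset of $\N$ is globally hyperbolic if and only if it is a past set.
\end{enumerate}
\end{lemma}

\begin{proof}
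Part (a) is standard; see \cite[Chapter 6]{HE}.

For (b), we may take $\V$ compact. Suppose that $\varepsilon_n\to0$, $z_n\to z$, and some past-directed $\varepsilon_n$-causal curve from $z_n$ reaches $\partial\V$. Up to their first hitting times, these curves are uniformly Lipschitz. A subsequence converges to a causal curve from $z$ to $\partial\V$, which is absurd. The same compactness shows that $J^-_\varepsilon(z')$ is closed.

For (c), a past set is clearly globally hyperbolic. Conversely, let $\E$ be open and globally hyperbolic. As long as a past-directed causal curve from $w\in\E$ is in $\E$, it lies in the causal past of $w$ relative to $\E$. That set is compact by (a), so the curve never leaves $\E$.
\end{proof}

\subsection{The energy inequality}
\begin{lemma}[Energy inequality and domain of dependence]\label{L:ENERGY}
Let $U$ be a solution on $\N$, and let $\E\subset\N$ be an open set whose part in $\{\tau_1\leq t\leq\tau_2\}$ has compact closure. Assume that for $\tau_1<t<\tau_2$, the boundary of $\E$ is Lipschitz, with outward conormal satisfying \eqref{E:CONORMAL} almost everywhere. This assumption holds for open past sets. If $A^\mu(U)\partial_\mu W=F$, then
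\[
\int_{\E\cap\Sigma_{\tau_2}}\langle A^0W,W\rangle\,dx
\leq\int_{\E\cap\Sigma_{\tau_1}}\langle A^0W,W\rangle\,dx
+\int_{\E\cap\{\tau_1<t<\tau_2\}}\big\langle 2F+(\partial_\mu A^\mu)W,W\big\rangle\,dx\,dt.
\]
Any solution $U'$ defined near the closure of this region and equal to $U$ on $\E\cap\Sigma_{\tau_1}$ equals $U$ throughout the region.
\end{lemma}

\begin{proof}
The boundary of an open past set is achronal, and hence a Lipschitz hypersurface \cite[Prop.~6.3.1]{HE}. Its tangent planes contain no timelike vector, which gives \eqref{E:CONORMAL}. The inequality is the divergence theorem for $\langle A^\mu W,W\rangle$, with the nonnegative lateral flux discarded. For the last statement, take $W=U-U'$. Then $F=(A^\mu(U')-A^\mu(U))\partial_\mu U'=O(|W|)$, and Gronwall's inequality applies.
\end{proof}

\section{The maximal Lagrangian development}\label{S:MAX}

\subsection{Comparison of two developments}
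\begin{proposition}[Uniqueness on the intersection]\label{P:UNIQUE}
Let $(\N_j,\eta_j,U_j)$, $j=1,2$, be Lagrangian developments from time $t_1$ that agree on $\N_1\cap\N_2\cap\Sigma_{t_1}$. Then they agree on $\N_1\cap\N_2$.
\end{proposition}

\begin{proof}
Fix $\alpha$, and let $[t_1,\tau_*)$ be the set of $\tau$ such that $(\tau,\alpha)\in\N_1\cap\N_2$; we assume that it is nonempty. Let $\mathcal T$ be the set of $\tau\in[t_1,\tau_*)$ such that $J_1^-(\tau,\alpha)\subset\N_2$ and the two developments agree on $J_1^-(\tau,\alpha)$. Then $\mathcal T$ is an interval containing $t_1$. It suffices to show that it is closed and open in $[t_1,\tau_*)$.

\emph{Closedness.} Let $\tau_n\in\mathcal T$ increase to $\tau<\tau_*$. The two metrics agree on $J_1^-(\tau_n,\alpha)$, so
\[
J_1^-(\tau_n,\alpha)\subset J_2^-(\tau_n,\alpha)\subset J_2^-(\tau,\alpha).
\]
The last set is a compact subset of $\N_2$. By Lemma~\ref{L:CAUSAL}(a), $J_1^-(\tau,\alpha)$ is the closure of the union of the sets on the left. It therefore lies in $\N_2$, and the developments agree on it by continuity.

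\emph{Openness.} Let $\tau\in\mathcal T$ and $K=J_1^-(\tau,\alpha)$. The local diffeomorphisms $\Phi_1$ and $\Phi_2$ agree on the compact set $K$. Hence, for $z$ in a neighborhood $\V$ of $K$, there is a unique point $\Psi(z)$ close to $z$ with $\Phi_2(\Psi(z))=\Phi_1(z)$. The map $\Psi$ is smooth, preserves $t$, and is the identity on $\V\cap\Sigma_{t_1}$.

The function $U_2\circ\Psi$ is a solution in the charts $\Phi_1$, with the same initial values as $U_1$. For $\tau'>\tau$ close to $\tau$, we have $J_1^-(\tau',\alpha)\subset\V$ by Lemma~\ref{L:CAUSAL}(b). Lemma~\ref{L:ENERGY} then gives $U_2\circ\Psi=U_1$ on this set. It follows that $\Psi$ maps the particle paths in this set to particle paths of the second development. Since it fixes their initial points, it is the identity there. Thus $\tau'\in\mathcal T$.
\end{proof}

\subsection{Existence, uniqueness, and stability}
\begin{theorem}[The maximal Lagrangian development]\label{T:MAX}
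Every datum $\data$ has a Lagrangian development
\[
\M=\M[\data]=\{(t,\alpha)\mid 0\leq t<T(\alpha)\},\qquad 0<T(\alpha)\leq\infty,
\]
of which all its Lagrangian developments are restrictions. In addition:
\begin{enumerate}
\item[(a)] \textup{(Restarting)}. Let $\N$ be a Lagrangian development from a time $t_1>0$ whose initial slice lies in $\M$ and carries the same values of $(\eta,U)$. Then $\N$ is a restriction of $\M$.
\item[(b)] \textup{(Stability)}. Let $\data_n\to\data$ in $H^3_{\mathrm{loc}}$. Each compact subset of $\M[\data]$ lies in $\M[\data_n]$ for large $n$, and $(\eta_n,U_n)\to(\eta,U)$ in $C^1$ on it.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\M$ be the union of all Lagrangian developments of $\data$. By Prop.~\ref{P:UNIQUE}, $\eta$ and $U$ are well defined on $\M$. A past-directed causal curve that starts in one member of the union stays in it, as in Lemma~\ref{L:CAUSAL}(c). So $\M$ is globally hyperbolic, and in particular it is a subgraph.

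To see that $T(\alpha)>0$, cut off $\data$ to a constant outside a small ball around $\alpha$ and apply Prop.~\ref{P:LWP}. The chronological past of an early point on the path of $\alpha$ is a development of $\data$.

For (a), Prop.~\ref{P:UNIQUE} shows that $\N$ agrees with $\M\cap\{t\geq t_1\}$ on their intersection. The union $\M\cup\N$ is open and globally hyperbolic, so it equals $\M$.

For (b), it suffices to work near one point $z\in\M$. Choose a later point $z^+$ on the same particle path and $\varepsilon>0$ such that $K=J^-_\varepsilon(z^+)$ is compact. We first construct the perturbed solutions near $K$ in the fixed charts $\Phi$.

For $w\in K$, consider the straight cone
\[
C(w)=\big\{(t,x)\ \big|\ |x-x(w)+(t(w)-t)v(w)|\leq(c(w)+\varepsilon/2)(t(w)-t)\big\},
\]
truncated at height at most $\delta$ and at $t=0$. By compactness, we can choose $\delta>0$, independent of $w$, with three properties.
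\begin{itemize}
\item $C(w)$ lies in one chart, and its lift lies in $K$, since its rulings are $\varepsilon$-causal.
\item Its lateral boundary satisfies \eqref{E:CONORMAL} strictly.
\item On each time slice, a cut-off of $U$ near $C(w)$ launches a solution for time $2\delta$, by Prop.~\ref{P:LWP}.
\end{itemize}

Suppose that for large $n$ we have solutions $U_n$, with data $\data_n$, on a neighborhood of $K\cap\{t\leq j\delta\}$, converging to $U$ in $C_tH^3_{\mathrm{loc}}$. For $j=0$, we start from the data themselves. Cover $K\cap\{j\delta\leq t\leq(j+1)\delta\}$ by the interiors of finitely many slight enlargements of cones $C(w)$, with bases in that neighborhood on $\Sigma_{j\delta}$.

On each cone, add a cut-off of $U_n-U$ to the cut-off of $U$ at time $j\delta$, and solve by Prop.~\ref{P:LWP}. By Lemma~\ref{L:ENERGY}, applied to the cones and to their intersections, the resulting solutions converge to $U$, agree on overlaps, and continue $U_n$. After finitely many steps, $U_n$ is defined near $K$ and converges to $U$ in $C^1$.

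For large $n$, curves in $K$ that are causal for $U_n$ are $(\varepsilon/2)$-causal for $U$. Hence the interior of $K$, which contains $z$, is globally hyperbolic for $U_n$. In Lagrangian form, it is a restriction of $\M[\data_n]$. The Lagrangian coordinates of $U_n$ converge in $C^1$ because the velocity fields do. This proves (b).
\end{proof}

\begin{remark}[The limit may have zero sound speed]\label{R:ZERO}
The proof of (b) uses only symmetric hyperbolicity, the implication from \eqref{E:CONORMAL} to $\xi_\mu A^\mu\geq0$, and the compactness of $J^-_\varepsilon(z^+)$. It therefore applies to a limiting solution with $c\equiv0$, provided that the equations are symmetric hyperbolic there. In that case $J^-(z)$ is a segment of a particle path, and Lemma~\ref{L:CAUSAL}(b) holds with the same proof.
\end{remark}

\section{The breakdown criterion}\label{S:BREAK}

The \emph{past of the particle} $\alpha$ is the open past set
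\[
\Past_\alpha=\bigcup_{t<T(\alpha)}J^-(t,\alpha)=\bigcup_{t<T(\alpha)}I^-(t,\alpha).
\]

\begin{theorem}[A particle is stopped only by a singularity in its past]\label{T:BREAK}
If $T(\alpha)<\infty$, then either $\sup_{\Past_\alpha}|\nabla U|=\infty$, or $U(\Past_\alpha)$ is not contained in any compact subset of $\mathcal O$.
\end{theorem}

\begin{proof}
Suppose that neither alternative holds. By the equations, all first Cartesian derivatives of $U$ are bounded on $\Past_\alpha$. Constants below may depend on these bounds.

\medskip
\noindent\textbf{Step 1: Reduction to an isolated tip.}
The matrix $\partial_\alpha\eta$ satisfies $\partial_t\partial_\alpha\eta=(\nabla v)\partial_\alpha\eta$ along particle paths. So it and its inverse are bounded on $\Past_\alpha$, and causal curves in $\Past_\alpha$ have $|d\alpha/dt|\leq C$. Hence the closure $\overline{\Past_\alpha}$ in $[0,\infty)\times\R^3$ is compact. It contains $(T(\alpha),\alpha)\notin\M$.

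Choose $q=(t_0,\beta)\in\overline{\Past_\alpha}\setminus\M$ with $t_0$ minimal. Then $t_0>0$. The set $\overline{\Past_\alpha}\cap\{t<t_0\}$ is a past subset of $\M$ that contains the segment below $q$. Thus $T(\beta)=t_0$, and $\Past:=\Past_\beta$ has the following properties: the assumed bounds hold on $\Past$, and $\Past\cap\{t\leq\tau\}$ has compact closure in $\M$ for each $\tau<t_0$. We will show that $q\in\M$, a contradiction.

\medskip
\noindent\textbf{Step 2: The slices of $\Past$ are uniformly star-shaped.}
Set $a(t)=\eta(t,\beta)$, $y=x-a(t)$, and $w=v-\dot a(t)$. As $t\uparrow t_0$, $U(t,\beta)$ converges to a state $\bar U\in\mathcal O$ with sound speed $\bar c$. Each point of $\Past$ at time $t_0-\ell$ is joined to the path of $\beta$ by a timelike curve in $\Past$ of duration less than $\ell$. So for small $\ell$, at such a point,
\begin{equation}\label{E:NEARTIP}
|U-\bar U|+|w|\leq C\ell,\qquad |y|\leq2\bar c\ell.
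\end{equation}
Let $\tau=t_0-\ell$ and $D_\ell=y(\Past\cap\Sigma_\tau)$. We claim that for small $\ell$, the map $y$ is injective on $\Past\cap\Sigma_\tau$, and $D_\ell$ is star-shaped with respect to every $b$ with $|b|\leq\bar c\ell/4$.

Take $z\in\Past\cap\Sigma_\tau$ and a timelike curve from $z$ to $(\tau',\beta)$, where $t_0-\ell/2<\tau'<t_0$. Write its position as $y_1(t)$. Define
\[
y_0(t)=\frac{\tau'-t}{\tau'-\tau}\,b,\qquad y_\lambda=\lambda y_1+(1-\lambda)y_0\quad(0\leq\lambda\leq1).
\]
Then $|\dot y_0|\leq\bar c/2$, and $y_\lambda(\tau')=0$ for all $\lambda$.

Consider the $\lambda_0$ for which the family $\{y_\lambda\}_{\lambda_0\leq\lambda\leq1}$ lifts continuously to timelike curves in $\M$ ending at $(\tau',\beta)$, starting from the given curve at $\lambda=1$. This set contains $1$ and is open. At a limit point of it, the lift extends, since all the lifted curves lie in the compact set $J^-(\tau',\beta)$.

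It remains to check that the limiting curve is timelike. The gradient bound along the lifted segments gives $|U(y_\lambda)-U(y_1)|\leq C(1-\lambda)\ell$. Also,
\[
\dot y_\lambda-w(y_\lambda)=\lambda\big(\dot y_1-w(y_1)\big)+(1-\lambda)\big(\dot y_0-w(y_1)\big)+w(y_1)-w(y_\lambda).
\]
With \eqref{E:NEARTIP}, these yield
\begin{align*}
|\dot y_\lambda-w(y_\lambda)|&\leq\lambda c(y_1)+(1-\lambda)(\bar c/2+C\ell),\\
c(y_\lambda)&\geq\lambda c(y_1)+(1-\lambda)(\bar c-C\ell).
\end{align*}
So $y_\lambda$ is timelike for $\lambda<1$ when $\ell$ is small. The whole family therefore lifts, and $D_\ell$ contains the segment from $y(z)$ to $b$.

If $b=0$, then $y_0$ lifts to the path of $\beta$. Hence $z$ is the endpoint of the lift, starting at $(\tau,\beta)$, of the segment from $0$ to $y(z)$. Thus $y(z)$ determines $z$, which proves the claim.

It follows that the domains $\ell^{-1}D_\ell$ are uniformly Lipschitz. The inverse of $y$ is Lipschitz on $D_\ell$ and extends to $\overline{D_\ell}$. So $y$ is injective on the compact closure of $\Past\cap\Sigma_\tau$, and hence on a neighborhood of it in $\M\cap\Sigma_\tau$. We may therefore regard $U(\tau,\cdot)$ as a smooth function of $y$ near $\overline{D_\ell}$.

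\medskip
\noindent\textbf{Step 3: An $H^3$ bound up to the tip.}
Stein's extension operator \cite[Chapter VI]{St} has uniform bounds on the domains $\ell^{-1}D_\ell$. The Gagliardo--Nirenberg inequality and scaling then give
\[
\|\nabla^2U\|_{L^4(D_\ell)}^2
\leq C\|\nabla U\|_{L^\infty(D_\ell)}\|\nabla^3U\|_{L^2(D_\ell)}+C\ell^{-1/2}\|\nabla U\|_{L^\infty(D_\ell)}^2.
\]
Differentiating the equations three times, we obtain
\[
|A^\mu(U)\partial_\mu\nabla^3U|\leq C\big(|\nabla^3U|+|\nabla^2U|^2+1\big).
\]
Let $X(\ell)=\|\nabla^3U\|_{L^2(D_\ell)}$ and fix a small $\ell_0$. Lemma~\ref{L:ENERGY} on $\Past$ yields
\[
X(\ell)^2\leq CX(\ell_0)^2+C\int_\ell^{\ell_0}r^{-1/2}\big(1+X(r)^2\big)\,dr.
\]
By Gronwall's inequality, $X(\ell)$ stays bounded as $\ell\downarrow0$.

\medskip
\noindent\textbf{Step 4: Continuation past the tip.}
On $\ell^{-1}D_\ell$, set $f(y)=U(\tau,\ell y)-\bar U$. Then
\[
\|f\|_{H^1}\leq C\ell,\qquad \|\nabla^3f\|_{L^2}=\ell^{3/2}X(\ell),
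\]
so $\|f\|_{H^3}\leq C\ell$. Its Stein extension $\tilde f$ belongs to $H^\infty(\R^3)$ and has $H^3$ norm at most $C\ell$.

By Step 2, $f$ itself is defined and smooth near $\ell^{-1}\overline{D_\ell}$, and $f-\tilde f$ vanishes to infinite order on this closed set. Let $\chi_r$ be a cut-off equal to $1$ near the set, supported within distance $r$ of it, with $|\nabla^k\chi_r|\leq C_kr^{-k}$. Then $\chi_r(f-\tilde f)\to0$ in $H^3$ as $r\to0$. So for small $r$, the function $\tilde f+\chi_r(f-\tilde f)$ has $H^3$ norm at most $C\ell$, and it equals $f$ on a \emph{neighborhood} of $\ell^{-1}\overline{D_\ell}$.

Fix $\ell$ so small that, by Prop.~\ref{P:LWP} at the constant state $\bar U$, this perturbation launches a solution for time $2$. Undoing the scaling, we obtain a smooth solution $\widetilde U$ on $[\tau,\tau+2\ell]\times\R^3$. At time $\tau$, it equals $U$ on a neighborhood $\V$ of $a(\tau)+\overline{D_\ell}$.

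By Lemma~\ref{L:ENERGY}, $\widetilde U\circ\Phi=U$ on $\Past\cap\{t\geq\tau\}$. Hence $a$ is a particle path of $\widetilde U$, and it continues past $t_0$. Moreover, for $t<t_0$, past-directed $\widetilde U$-causal curves from $(t,a(t))$ lift to $J^-(t,\beta)$. So the $\widetilde U$-causal past of $(t_0,a(t_0))$ meets $\Sigma_\tau$ inside $a(\tau)+\overline{D_\ell}$.

By Lemma~\ref{L:CAUSAL}(b), for small $\delta>0$, the $\widetilde U$-chronological past of $(t_0+\delta,a(t_0+\delta))$ meets $\Sigma_\tau$ inside $\V$. Give its particles the labels that they have in $\M$ at time $\tau$. This produces a Lagrangian development from time $\tau$ that contains $q$. By Theorem~\ref{T:MAX}(a), $q\in\M$.
\end{proof}

\section{Collisions and the dichotomy for Cartesian developments}\label{S:DICH}

\subsection{Cartesian developments as subsets of $\M$}
We call an open past subset of $\M$ \emph{injective} if $\Phi$ is injective on it. By Theorem~\ref{T:MAX} and Lemma~\ref{L:CAUSAL}(c), Cartesian developments correspond bijectively to injective sets containing $\Sigma_0$. Extension corresponds to inclusion. The union of a chain of injective sets is injective, so by Zorn's lemma, every Cartesian development extends to an MGHD.

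\begin{definition}[Collisions]
A \emph{collision} is a pair of distinct points $z_1,z_2\in\M$ with $\Phi(z_1)=\Phi(z_2)$. It is \emph{supersonic} if $|v_1-v_2|>c_1+c_2$, where $v_j=v(z_j)$ and $c_j=c(z_j)$.
\end{definition}

\begin{lemma}[Adding a neighborhood of $\Sigma_0$]\label{L:COMPLETE}
Let $\E$ be an injective set, possibly empty, with compact closure in $\M$. Let $\V$ be a neighborhood of $\Sigma_0$ in $\M$. There is an injective set that contains $\E\cup\Sigma_0$ and is contained in $\E\cup\V$.
\end{lemma}

\begin{proof}
We may take $\V$ open. Let $\V'$ be the set of $(t,\alpha)\in\V$ for which there is an $r>0$ such that $|\eta(t,\alpha)-\alpha|<r$, the ball $\{t\}\times\overline{B_{2r}(\alpha)}$ lies in $\M$, and $|\partial_\alpha\eta-I|<1/2$ on this ball. The set $\V'$ is open and contains $\Sigma_0$.

Suppose that $(t,\alpha),(t,\alpha')\in\V'$ have the same image, with radii $r\geq r'$. Then $|\alpha-\alpha'|<2r$. Since $\eta(t,\cdot)$ is injective on $B_{2r}(\alpha)$, we get $\alpha=\alpha'$.

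By Lemma~\ref{L:CAUSAL}(b), $\N_0=\{z\mid J^-(z)\subset\V'\}$ is therefore an injective set containing $\Sigma_0$. Choose $\delta>0$ with $\overline\E\cap\{t\leq\delta\}\subset\N_0$. The two points of a collision have the same time, so $\E\cup(\N_0\cap\{t<\delta\})$ is injective.
\end{proof}

\begin{lemma}[The first collision is supersonic]\label{L:FIRST}
If an open past set $\E\subset\M$ contains a collision, then it contains a supersonic collision $\{z_1,z_2\}$ that is the only collision in $J^-(z_1)\cup J^-(z_2)$.
\end{lemma}

\begin{proof}
Let $\{w_1,w_2\}\subset\E$ be a collision. Choose $\varepsilon>0$ such that $K=J^-_\varepsilon(w_1)\cup J^-_\varepsilon(w_2)$ is a compact subset of $\E$. Since $\Phi$ is locally injective, the collisions form a compact subset of $K\times K$. None occurs at $t=0$. Let $\{z_1,z_2\}$ be one of least time.

Suppose that $|v_1-v_2|<c_1+c_2+2\varepsilon$. Then some $u\in\R^3$ satisfies $|u-v_j|<c_j+\varepsilon$ for both $j$. The line through $\Phi(z_1)$ with velocity $u$ lifts, near each $z_j$, to an $\varepsilon$-causal curve. Following the two lifts to the past gives an earlier collision in $K$, a contradiction. So $\{z_1,z_2\}$ is supersonic.

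Finally, $J^-(z_1)\cup J^-(z_2)$ lies in $K$, and $z_1,z_2$ are its only points at time $t(z_1)$.
\end{proof}

\subsection{The main theorem}
\begin{theorem}[One MGHD or a continuum]\label{T:DICH}
For every datum, the following statements are equivalent.
\begin{enumerate}
\item[(i)] There is exactly one MGHD.
\item[(ii)] One Cartesian development extends all the others.
\item[(iii)] $\M$ contains no collision.
\item[(iv)] $\M$ contains no supersonic collision.
\end{enumerate}
If they fail, there are exactly $2^{\aleph_0}$ MGHDs. Any two of these have a common point at which their velocities differ by more than the sum of their sound speeds.
\end{theorem}

\begin{proof}
Lemma~\ref{L:FIRST} shows that (iii) and (iv) are equivalent. If (iii) holds, then $\M$ itself is injective, which gives (ii), and (ii) gives (i).

The union of two distinct maximal injective sets is not injective. By Lemma~\ref{L:FIRST}, it contains a supersonic collision, necessarily with one point in each set. This proves the last sentence of the theorem. There are at most $2^{\aleph_0}$ open subsets of $\M$. So it remains to construct $2^{\aleph_0}$ MGHDs when (iii) fails.

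Let $\{z_1,z_2\}$ be given by Lemma~\ref{L:FIRST}, and let $e$ be the unit vector in the direction of $v_1-v_2$. For small $\lambda\in\R$, let $z_j^\lambda$ be the point near $z_j$ with $\Phi(z_j^\lambda)=\Phi(z_j)+(0,\lambda e)$. Set
\[
\E_\lambda=I^-(z_1^\lambda)\cup I^-(z_2^\lambda).
\]

\emph{The set $\E_\lambda$ is injective for small $|\lambda|$.} Otherwise, there are $\lambda_n\to0$ and collisions $\{a_n,b_n\}\subset\E_{\lambda_n}$. By Lemma~\ref{L:CAUSAL}(b), a subsequence converges to a pair of points in $J^-(z_1)\cup J^-(z_2)$ with the same image. These points are distinct, since $\Phi$ is locally injective. After relabelling, we thus have $a_n\to z_1$ and $b_n\to z_2$.

For large $n$, it follows that $a_n\in I^-(z_1^{\lambda_n})$ and $b_n\in I^-(z_2^{\lambda_n})$. The two connecting causal curves have the same Cartesian endpoints, and their common duration is positive and tends to $0$. Their common mean velocity $u_n$ satisfies $|u_n-v_j|\leq c_j+o(1)$ for both $j$. This contradicts $|v_1-v_2|>c_1+c_2$.

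\emph{For small $\lambda<\lambda'$, the set $\E_\lambda\cup\E_{\lambda'}$ is not injective.} Follow to the past the line with velocity $v_1$ through $\Phi(z_1^{\lambda'})$ and the line with velocity $v_2$ through $\Phi(z_2^\lambda)$. They meet after the short time $(\lambda'-\lambda)/|v_1-v_2|$. Their lifts near $z_1$ and $z_2$ are timelike. They therefore give a collision between $I^-(z_1^{\lambda'})$ and $I^-(z_2^\lambda)$.

By Lemma~\ref{L:COMPLETE}, each $\E_\lambda$ lies in an MGHD. By the second claim, these MGHDs are pairwise distinct.
\end{proof}

\begin{corollary}[Determinism up to the sonic speed]\label{C:SONIC}
Fix $u\in\R^3$. Any two Cartesian developments of a datum on which $|v-u|\leq c$ agree on their intersection, and their union is a Cartesian development. If $|v-u|\leq c$ on $\M$, then the MGHD is unique.
\end{corollary}

\begin{proof}
Two points with $|v-u|\leq c$ cannot form a supersonic collision. Now apply Lemma~\ref{L:FIRST}.
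\end{proof}

\section{An application: The failure of classical determinism}\label{S:FAIL}

Let $\mathscr F$ be the set of data with more than one MGHD. By Theorem~\ref{T:DICH}, each of them has a continuum of mutually contradictory MGHDs.

\subsection{An arbitrary equation of state}
\begin{theorem}[Stable failure, and sharpness of the sonic threshold]\label{T:FAIL}\leavevmode
\begin{enumerate}
\item[(a)] $\mathscr F$ is open in the $H^3_{\mathrm{loc}}$ topology on data.
\item[(b)] For every constant state at rest and every $M>1$, $\mathscr F$ contains a compactly supported perturbation of this state. This datum has two Cartesian developments that satisfy $|v|<Mc$ everywhere and disagree on their overlap.
\item[(c)] Let $P$ be a point, with $t(P)>0$, of a Cartesian development of any datum $\data$, and let $R>0$. There is a datum equal to $\data$ on $B_R(0)$ that has two MGHDs taking different values at $P$. In particular, $\mathscr F$ is dense in $C^\infty_{\mathrm{loc}}$.
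\end{enumerate}
\end{theorem}

Constant states that are not at rest are covered by Galilean invariance. By (a), the examples persist under all small perturbations, including those with vorticity and variable entropy.

\begin{proof}
(a) Suppose that $\eta(t,\alpha_1)=\eta(t,\alpha_2)=x$ with $\alpha_1\neq\alpha_2$. By Theorem~\ref{T:MAX}(b) and the inverse function theorem, the flow map of any nearby datum takes the value $x$ at time $t$ near both $\alpha_1$ and $\alpha_2$. So collisions persist.

(b) Let $\bar c$ be the sound speed of the state. Choose $V\in(\bar c,M\bar c)$ and $r\in(\bar c/(2V),1/2)$. Let $Q=[-1,1]\times[-3,3]^2$, and let $\phi$ be an even mollification of $V\operatorname{dist}(\cdot,\R^3\setminus Q)$ at a scale smaller than $1/2-r$. Keep $p$ and $s$ constant, and take $\mathring v=\nabla\phi$.

Then $|\mathring v|\leq V$, and $\mathring v=\pm Ve_1$ on the balls $B_r(\mp e_1/2)$. Each ball determines a constant solution on a cone of height $r/\bar c>1/(2V)$. The two central particles therefore collide at $x=0$ at time $1/(2V)$. Apply Lemma~\ref{L:COMPLETE} to a slightly smaller version of each cone, with $\V=\{|v|<Mc\}$. This gives the two developments.

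(c) Write $P=(t,x)$. Take a slightly later point $P^+$ on the particle path through $P$. Enlarge $R$ so that $B_R(0)$ contains $J^-(P^+)\cap\Sigma_0$ in its interior. Change the datum outside $B_R(0)$ so that it is constant on the ball $B_{2\bar ct}(x-tVe_1)$, with velocity $Ve_1$ and sound speed $\bar c$. This is possible for all large $V$.

The new maximal Lagrangian development contains two injective sets with compact closure whose images contain $P$. One is the chronological past of a point between $P$ and $P^+$. The other is a cone carrying the constant solution. By Lemma~\ref{L:COMPLETE}, each lies in an MGHD. For large $V$, their velocities at $P$ differ.
\end{proof}

\subsection{Ideal gases}
\begin{theorem}[Generic fast flows, gases at rest, and simple waves]\label{T:GAS}
Let $p=\varrho^\gamma e^s$.
\begin{enumerate}
\item[(a)] There is an open dense set of $\mathring v\in C_c^\infty(\R^3;\R^3)$ such that, for all smooth $\mathring p>0$ and $\mathring s$, we have $(\mathring p,\Lambda\mathring v,\mathring s)\in\mathscr F$ for all sufficiently large $\Lambda$. This set contains every $\mathring v$ for which, at some point, $\mathring v\neq0$ and $\nabla\mathring v$ has no negative real eigenvalue.
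\item[(b)] If $\gamma<3$, then $\mathscr F$ contains an isentropic datum with $\mathring v\equiv0$ that is constant outside a ball.
\item[(c)] Consider an isentropic plane-symmetric simple wave: the datum depends only on $x^1$, $v^2=v^3=0$, and $v^1-2c/(\gamma-1)$ is constant. Assume that $c=c_L$ for $x^1\leq-1$, $c=c_R$ for $x^1\geq1$, and $c_R\leq c\leq c_L$ everywhere. Then the MGHD is unique if and only if
\begin{equation}\label{E:THRESHOLD}
(3-\gamma)\,c_L\leq(\gamma+1)\,c_R.
\end{equation}
\end{enumerate}
\end{theorem}

For $\gamma=7/5$, condition \eqref{E:THRESHOLD} says that the pressure ratio across the wave is at most $(3/2)^7\approx17.1$. Part (b) shows that the hypothesis of Corollary~\ref{C:SONIC} cannot be imposed on the datum alone.

\begin{proof}
(a) We use the variable $\pi=p^{(\gamma-1)/(2\gamma)}$ of Makino--Ukai--Kawashima \cite{MUK}. The equations become
\[
\frac{4\gamma}{(\gamma-1)^2}\B\pi+\frac{2\gamma}{\gamma-1}\pi\dive v=0,\qquad
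e^{-s/\gamma}\B v+\frac{2\gamma}{\gamma-1}\pi\nabla\pi=0,\qquad \B s=0.
\]
This system is symmetric hyperbolic for all real $\pi$, with $c^2=\gamma e^{s/\gamma}\pi^2$. Positivity of $\pi$ is preserved along particle paths.

The scaling $(\pi,v,s)(t,x)\mapsto(\pi/\Lambda,v/\Lambda,s)(t/\Lambda,x)$ preserves solutions and collisions. It turns our datum into $(\mathring\pi/\Lambda,\mathring v,\mathring s)$, which tends to $(0,\mathring v,\mathring s)$ as $\Lambda\to\infty$. The limiting datum has the free-streaming solution $\pi=0$, $\eta=\alpha+t\mathring v(\alpha)$ on
\[
\N=\{(t,\alpha)\mid \det(I+t'\nabla\mathring v(\alpha))>0\text{ for }0\leq t'\leq t\}.
\]
Suppose that $\N$ contains a collision. By Remark~\ref{R:ZERO} and the proof of Theorem~\ref{T:FAIL}(a), the collision persists for all large $\Lambda$.

The set of $\mathring v$ for which $\N$ contains a collision is open, by the inverse function theorem. Suppose that $\mathring v(\alpha)\neq0$ and that $\nabla\mathring v(\alpha)$ has no negative real eigenvalue. Then the path of $\alpha$ stays in $\N$ forever. It eventually leaves the support of $\mathring v$ and meets a particle at rest, whose path also stays in $\N$. This is a collision.

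Finally, any $\mathring v$ acquires such a point if we add an arbitrarily small multiple of a field that is supported away from $\mathring v$ and is a nonzero constant on some ball. So the set is dense.

(b) Choose a datum at rest, with constant entropy, such that $c^2=(\gamma-1)|x^1|$ on $\{|x^1|\geq\delta\}\cap[-L,L]^3$. On the labels with $\alpha^1<0$, this sound speed gives the exact solution
\[
\eta=\alpha+\tfrac12t^2e_1,\qquad v=te_1,\qquad c^2=(\gamma-1)|\alpha^1|,
\]
because $\nabla p/\varrho=\nabla c^2/(\gamma-1)=-e_1$.

Its causal curves satisfy $|d\alpha/dt|\leq c$, and so $\big|\frac{d}{dt}|\alpha^1|^{1/2}\big|\leq\frac12\sqrt{\gamma-1}$. Since $\gamma<3$, on the causal past of $z=(\sqrt2,-e_1)$ we have
\[
|\alpha^1|^{1/2}\geq1-\sqrt{(\gamma-1)/2}>0.
\]
This past is also bounded. So for small $\delta$ and large $L$, the chronological past of a point slightly later than $z$ is a development of our datum, and $z\in\M$. The mirror-image argument gives $(\sqrt2,e_1)\in\M$. Both particles are at $x=0$ at time $\sqrt2$.

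(c) By the uniqueness in Theorem~\ref{T:MAX}, the solution on $\M$ is invariant under translations and reflections of $(x^2,x^3)$. It is therefore plane-symmetric, with $v^2=v^3=0$, and it is isentropic.

The Riemann invariants $v^1\pm2c/(\gamma-1)$ are constant along the curves with velocity $(v^1\pm c)e_1$. These curves are causal, so they reach $\Sigma_0$. Hence on all of $\M$, the quantity $v^1-2c/(\gamma-1)$ is constant and $c_R\leq c\leq c_L$.

For two such states with $c_1\geq c_2$, the inequality $|v_1-v_2|>c_1+c_2$ is equivalent to $(3-\gamma)c_1>(\gamma+1)c_2$. If \eqref{E:THRESHOLD} holds, there is thus no supersonic collision, and Theorem~\ref{T:DICH} gives uniqueness.

If \eqref{E:THRESHOLD} fails, then the end states satisfy $v_L^1-c_L>v_R^1+c_R$. They determine constant solutions on
\[
\{x^1<-1+(v_L^1-c_L)t\}\qquad\text{and}\qquad\{x^1>1+(v_R^1+c_R)t\},
\]
respectively. These regions overlap for large $t$, so $\M$ contains a collision.
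\end{proof}

\appendix
\section{Notation}
\begin{center}
\begin{tabular}{|l|l|}
\hline
Symbol & Description / Reference\\ \hline\hline
$U$, $\mathcal O$, $\B$, $A^\mu$, $c$ & State, state space, and equations, \eqref{E:EULER}\\ \hline
$\eta$, $\Phi=(t,\eta)$ & Flow map and Cartesian charts, Sect.~\ref{S:REGIONS}\\ \hline
$I^-$, $J^-$, $J^-_\varepsilon$ & Chronological, causal, and widened pasts, Sect.~\ref{S:REGIONS}\\ \hline
$\M$, $T(\alpha)$ & Maximal development and lifespan, Theorem~\ref{T:MAX}\\ \hline
$\Past_\alpha$ & Past of a particle, Sect.~\ref{S:BREAK}\\ \hline
$\mathscr F$ & Data with more than one MGHD, Sect.~\ref{S:FAIL}\\ \hline
\end{tabular}
\end{center}

\begin{thebibliography}{AS26}

\bibitem[AS20]{AS20} L.~Abbrescia and J.~Speck, \emph{Remarkable localized integral identities for $3D$ compressible Euler flow and the double-null framework}, arXiv:2003.02815.

\bibitem[AS22]{AS22} L.~Abbrescia and J.~Speck, \emph{The emergence of the singular boundary from the crease in $3D$ compressible Euler flow}, arXiv:2207.07107.

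\bibitem[AS26]{AS26} L.~Abbrescia and J.~Speck, \emph{The emergence of the Cauchy horizon from the crease for $3D$ compressible Euler flow}, arXiv:2609.03101.

\bibitem[ASY]{ASY} L.~Abbrescia, J.~Speck, and D.~Yu, \emph{Two global stability theorems for small-data $3D$ compressible Euler solutions: Unique maximal globally hyperbolic developments with gradient-blowup \& smooth global existence in the entire spacetime}, arXiv:2609.08158.

\bibitem[CBG]{CBG} Y.~Choquet-Bruhat and R.~Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. \textbf{14} (1969), 329--335.

\bibitem[C]{C} D.~Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, 2007.

\bibitem[CM]{CM} D.~Christodoulou and S.~Miao, \emph{Compressible flow and Euler's equations}, International Press, 2014.

\bibitem[ERS]{ERS} F.~Eperon, H.~Reall, and J.~Sbierski, \emph{Predictability of subluminal and superluminal wave equations}, Comm. Math. Phys. \textbf{368} (2019), 585--626.

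\bibitem[HE]{HE} S.~Hawking and G.~Ellis, \emph{The large scale structure of space-time}, Cambridge University Press, 1973.

\bibitem[K]{K} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. \textbf{58} (1975), 181--205.

\bibitem[M]{M} A.~Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem[MUK]{MUK} T.~Makino, S.~Ukai, and S.~Kawashima, \emph{Sur la solution \`a support compact de l'\'equation d'Euler compressible}, Japan J. Appl. Math. \textbf{3} (1986), 249--257.

\bibitem[Sb]{Sb} J.~Sbierski, \emph{On the existence of a maximal Cauchy development for the Einstein equations: a dezornification}, Ann. Henri Poincar\'e \textbf{17} (2016), 301--329.

\bibitem[SV]{SV} S.~Shkoller and V.~Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. \textbf{237} (2024); arXiv:2310.08564.

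\bibitem[St]{St} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem[W]{W} W.~W.-Y.~Wong, \emph{A comment on the construction of the maximal globally hyperbolic Cauchy development}, J. Math. Phys. \textbf{54} (2013), 113511.

\end{thebibliography}

\end{document}
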